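\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\fin}{f_{\rm in}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\normm}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}

\begin{document}

\title[Global quasineutral limit and Landau damping]{On the global quasineutral limit and Landau damping for the Vlasov--Benney equation}
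\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Vlasov--Benney equation, and the Vlasov--Poisson system for ions that approximates it, near Penrose stable equilibria in $\R^d$, $d\geq3$. We prove that small Sobolev perturbations give global solutions which are Landau damped and scatter, with a threshold and constants independent of the Debye length $\eps\in[0,1]$. We then justify the quasineutral limit uniformly for all times, with rate $\eps^2$. The proof pairs the vector field $t\partial_x+\partial_v$ with two bounded Fourier multipliers that are monotone along free transport.
\end{abstract}

\maketitle

\section{Introduction}

In most plasmas the Debye length is far smaller than the scale of observation, and it is customary to set it equal to zero. For the ions, this quasineutral limit turns the Poisson equation into a pointwise relation between the potential and the density. The resulting kinetic model is the Vlasov--Benney equation. Its force has one derivative less than the unknown, so even its local solvability is delicate: it is ill-posed in Sobolev spaces near unstable velocity profiles \cite{BN,HKN}.

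Two theories are available near stable profiles. Han-Kwan and Rousset \cite{HKR} solved the Vlasov--Benney equation and justified the limit, for a short time. For a fixed positive Debye length, Bedrossian, Masmoudi and Mouhot \cite{BMM} proved global stability and Landau damping in $\R^3$ for Sobolev data. Their argument uses the two derivatives gained from the Poisson equation, and this gain disappears in the limit.

Here we prove global stability without any gain from the Poisson equation. We obtain global solutions of the Vlasov--Benney equation for an open set of Sobolev data, and the quasineutral limit on the whole time axis. The method comes from the work of Li, Liu and Wang \cite{LLW} on the radius of analyticity for the Boltzmann equation.

\subsection{Vlasov--Poisson system for ions}

The distribution $F(t,x,v)$ of ions at position $x\in\R^d$ with velocity $v\in\R^d$, in a bath of thermalized electrons, obeys
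\begin{equation*}
\partial_tF+v\cdot\partial_xF-\partial_x\phi\cdot\partial_vF=0,\qquad -\eps^2\Delta_x\phi+e^{\phi}=\int_{\R^d}F\,dv,
\end{equation*}
where $\eps$ is the Debye length. One often replaces $e^\phi$ by $1+\phi$, which gives the screened Vlasov--Poisson system. Let $\mu(v)$ be an equilibrium of unit mass and write $F=\mu+f$. Both models then take the form
\begin{equation}\label{vla}
\partial_tf+v\cdot\partial_xf+E\cdot\partial_v(\mu+f)=0,\qquad E=-\partial_x\phi,\qquad f|_{t=1}=\fin,
\end{equation}
\begin{equation}\label{poi}
(1-\eps^2\Delta_x)\phi+P(\phi)=\rho:=\int_{\R^d}f\,dv,\qquad P(\phi)=\kappa\,(e^\phi-1-\phi),
\end{equation}
with $\kappa\in\{0,1\}$ and $\eps\in[0,1]$. The system is autonomous, and starting at $t=1$ only shortens the formulas. For $\eps=0$ and $\kappa=0$ we have $\phi=\rho$, and \eqref{vla} is the Vlasov--Benney equation
\begin{equation}\label{vb}
\partial_tF+v\cdot\partial_xF-\partial_x\rho\cdot\partial_vF=0.
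\end{equation}
For $\eps=0$ and $\kappa=1$ we get its isothermal version, with $\phi=\log(1+\rho)$.

From now on $\mu$ is any real Schwartz function, of any mass, that satisfies the Penrose condition
\begin{equation}\label{pen}
\inf_{\operatorname{Re}z\geq0,\ |e|=1,\ 0\leq\theta\leq1}\big|1+\theta\mathcal L(z,e)\big|>0,\qquad
\mathcal L(z,e)=\int_0^\infty e^{-zr}\,r\,\hat\mu(re)\,dr .
\end{equation}
This is the condition of \cite{HKR} for a homogeneous profile. It is open in $\mu$, and it holds for the vacuum $\mu=0$. For $d\geq3$ it also holds for every positive radial $\mu$, in particular for Maxwellians. Indeed, the one-dimensional marginal $M$ of such a $\mu$ satisfies $M'(u)<0$ for $u>0$. Hence $\mathcal L=\int_0^\infty-2uM'(u)(z^2+u^2)^{-1}du$ takes no negative value on $\operatorname{Re}z\geq0$, and it tends to zero at infinity.

\subsection{Notations and function spaces}

We fix
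\[
d\geq3,\qquad q>\frac d2,\qquad N\geq d+5,\qquad n=\Big\lfloor\frac d2\Big\rfloor+1,
\]
with $N$ an integer, so that $N\geq2n+3$. We write $A\lesssim B$ if $A\leq CB$ with $C$ depending only on $d,q,N$ and $\mu$. In particular, such constants depend neither on $\eps$ nor on time.

Let $\jb{\cdot}=(1+|\cdot|^2)^{1/2}$ and $w=\jb v^q$. The inner product and the norm of $L^2_{x,v}$ are $(\cdot,\cdot)$ and $\norm{\cdot}$. The Fourier transform is
\[
\hat h(k,\eta)=\iint e^{-ik\cdot x-i\eta\cdot v}h(x,v)\,dx\,dv,
\]
and likewise for functions of $x$ alone or of $v$ alone. We set
\[
\norm{h}_{H^m_q}=\sum_{|\alpha|\leq m}\norm{w\,\partial_{x,v}^\alpha h},\qquad \norm{\psi}_{\dot H^{1/2}}=\norm{|k|^{1/2}\hat\psi}_{L^2}.
\]
The transport operator and the vector fields that commute with it are
\[
\T=\partial_t+v\cdot\partial_x,\qquad H=t\partial_x+\partial_v,\qquad Z=(\partial_x,H).
\]
For $\alpha\in\mathbb Z_+^{2d}$, $Z^\alpha$ is the corresponding product of components of $Z$. We put
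\[
\normm{h(t)}_m=\sum_{|\alpha|\leq m}\norm{wZ^\alpha h(t)}=\norm{h^\sharp(t)}_{H^m_q},\qquad h^\sharp(t,x,v)=h(t,x+tv,v).
\]
At $t=1$ this norm is equivalent to that of $H^m_q$.

\begin{definition}
A solution on an interval $I$ is a function $f\in C(I;H^{N-1}_q)$, together with potentials $\phi(t)\in L^2\cap L^\infty$, such that \eqref{vla} and \eqref{poi} hold in the sense of distributions.
\end{definition}

\subsection{Regularity analysis for a toy model}

Consider the free equation $\T g=0$. In Fourier variables $\T$ becomes $\partial_t-k\cdot\partial_\eta$, so $\hat g$ is constant along the lines $\eta=\xi-tk$. The two weights
\begin{equation}\label{W}
W_1=\frac{|k|}{\jb\eta^{3}},\qquad W_2=\frac{|\eta+tk|}{t^2\jb{\eta/t}^{3}}
\end{equation}
have integral at most $2$ along each of these lines. For $W_1$ this is immediate, and for $W_2$ one uses the time variable $1/t$. Therefore
\begin{equation}\label{toy}
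\int_1^\infty\!\!\iint(W_1+W_2)\,|\hat g|^2\,dk\,d\eta\,dt\lesssim\norm{g(1)}^2 .
\end{equation}

The part with $W_1$ is the classical averaging lemma \cite{GLPS}: the average of $g$ against a fixed function of $v$ gains half a derivative in $x$. The part with $W_2$ concerns averages against a function that is itself freely transported, and hence oscillates in $v$ at frequency $t$. These averages also gain half a derivative, together with a decay factor $t^{-(d-1)/2}$.

The worst term in the energy estimate for \eqref{vb} is
\[
\big(\partial_xZ^\alpha\rho\cdot\partial_vf,\ Z^\alpha f\big),\qquad|\alpha|=N.
\]
It loses one derivative, and $\partial_vf$ has size $t$. But it is the pairing of one average of each kind. The two half derivatives can thus pay for the lost derivative, and the decay can pay for the factor $t$ as soon as $d\geq3$. Our task is to prove \eqref{toy} in the presence of the field and of the background $\mu$.

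\subsection{Main results}

\begin{theorem}[Global estimate]\label{thm:global}
Assume \eqref{pen}. There are $\delta_0>0$ and $C$, depending only on $d,q,N$ and $\mu$, with the following property. Let $\eps\in[0,1]$, $\kappa\in\{0,1\}$ and
\[
\delta:=\norm{\fin}_{H^N_q}\leq\delta_0 .
\]
Then \eqref{vla}--\eqref{poi} has a unique solution on $[1,\infty)$, and
\begin{equation}\label{main}
\sup_{t\geq1}\normm{f(t)}_N+\Big(\int_1^\infty\norm{|k|^{1/2}\jb{tk}^N\hat\phi(t)}_{L^2}^2\,dt\Big)^{1/2}\leq C\delta .
\end{equation}
The density and the potential satisfy
\begin{equation}\label{decay}
\begin{aligned}
\norm{\partial_x^\beta(\rho,\phi)(t)}_{L^2}&\leq C\delta\,t^{-|\beta|}&&\text{for }|\beta|\leq N,\\
\norm{\partial_x^\beta(\rho,\phi)(t)}_{L^\infty}&\leq C\delta\,t^{-\frac d2-|\beta|}&&\text{for }|\beta|\leq N-n.
\end{aligned}
\end{equation}
Moreover $f^\sharp(t)$ converges in $H^{N-1}_q$, as $t\to\infty$, to some $f_\infty\in H^N_q$.
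\end{theorem}

\begin{theorem}[Quasineutral limit]\label{thm:limit}
Fix $\kappa$. Let $f^\eps$ and $f^0$ be the solutions of Theorem \ref{thm:global} with Debye lengths $\eps$ and $0$, and with data $\fin^\eps$ and $\fin^0$. Then
\begin{multline*}
\sup_{t\geq1}\Big(\norm{w(f^\eps-f^0)(t)}+\norm{(\phi^\eps-\phi^0)(t)}_{L^2}\Big)
+\norm{\phi^\eps-\phi^0}_{L^2(1,\infty;\dot H^{1/2})}\\
\lesssim\norm{w(\fin^\eps-\fin^0)}+\eps^2 .
\end{multline*}
The same bound holds for $\norm{w(f^\eps_\infty-f^0_\infty)}$. If the right-hand side tends to zero, then so does $\sup_{t\geq1}\normm{(f^\eps-f^0)(t)}_{N-1}$.
\end{theorem}

These theorems need no decay in $x$ beyond square integrability. For integrable data we recover the full decay rate of free transport.

\begin{theorem}[Integrable data]\label{thm:loc}
In Theorem \ref{thm:global}, suppose also that $N\geq d+9$ and $\fin\in W^{N-8,1}(\R^{2d})$. Then, for $|\beta|\leq N-d-9$ and uniformly in $\eps\in[0,1]$,
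\[
\norm{\partial_x^\beta(\rho,\phi)(t)}_{L^\infty}\lesssim\big(\delta+\norm{\fin}_{W^{N-8,1}}\big)\,t^{-d-|\beta|}.
\]
\end{theorem}

\begin{remark}
The field $E$ is Lipschitz, so $\mu+f$ stays nonnegative if it is so initially. The choice $\mu=0$, $\eps=\kappa=0$ gives the stability of vacuum for \eqref{vb}. Our proof does not cover $d\leq2$ or the torus.
\end{remark}

\subsection{Related literature}

Equation \eqref{vb} was solved locally in time for analytic data by Jabin and Nouri \cite{JN}, and in one dimension for Sobolev data with one bump in velocity by Bardos and Besse \cite{BB}. Ill-posedness without a stability condition is proved in \cite{BN,HKN,Bar}.

The study of quasineutral limits goes back to Grenier \cite{Gre} for analytic data and to Brenier \cite{Bre} for cold plasmas; see \cite{HK} for ions. Instabilities, and convergence to stable stationary profiles in one dimension, are treated in \cite{HKH}. The closest result to ours is \cite{HKR}. It concerns Sobolev data on $\mathbb T^d$, not necessarily small, that satisfy a Penrose condition at every point. It gives local well-posedness of \eqref{vb} and the limit $\eps\to0$ on a short time interval independent of $\eps$. The observation that averaging twice recovers one full derivative is due to that paper.

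Nonlinear Landau damping was first proved on the torus by Mouhot and Villani \cite{MV}. In the whole space with $\eps=1$, it was obtained in finite regularity in \cite{BMM}, and by Lagrangian methods in \cite{HNR,HNX}. Stability of vacuum is proved in \cite{BD} for the unscreened system and in \cite{IRW} for the screened one. The results of \cite{BMM,HNR,HNX} ask for smallness in norms that involve integration in $x$. Rescaling to $\eps=1$ replaces $\fin(x,v)$ by $\fin(\eps x,v)$, so they apply only to data whose size vanishes with $\eps$.

We know of no earlier theorem that gives global solutions of \eqref{vb} for an open set of Sobolev data, or the quasineutral limit towards such solutions for all time.

\subsection{Methodology}

We take two devices from \cite{LLW}. The first is to estimate powers of $H$ in place of plain derivatives. Since $[H,\T]=0$ and $t\partial_x=H-\partial_v$, a bound on $H^mf$ that is uniform in time yields a gain of $t^{-m}$ on spatial derivatives. Such vector fields appear earlier in \cite{Smu,CLN,CLX}. The second is to insert in the energy a bounded Fourier multiplier whose commutator with $\T$ has a sign; see \cite[Appendix B]{LLW} and \cite{AHL}. In \cite{LLW} this commutator is balanced against the diffusion due to collisions. We have no diffusion, so our multipliers must be exactly monotone.

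The symbol $k\cdot\eta/(|k|\jb\eta)$ is monotone, and it was used for averaging lemmas by Jabin, Lin and Tadmor \cite{JLT}; see also \cite{AL}. However, its commutator with $E\cdot\partial_v$ is unbounded on the region $|\eta|\gg t|k|$. We modify the symbol there without losing monotonicity. The modified symbol $\lambda$, defined in \eqref{lam}, serves three purposes.
\begin{itemize}
\item It controls the weight $W_1$ along the nonlinear flow.
\item Evaluated on the symbols of $H$ and $t^{-1}\partial_v$, it controls $W_2$. This substitution is the pseudo-conformal symmetry of free transport, used for the Vlasov--Poisson system in \cite{FOPW}.
\item It is $O(\jb\eta^{-1})$ on the frequencies that the background $\mu$ can excite. This lets us use \eqref{pen} along the nonlinear flow with no loss of derivatives.
\end{itemize}
The scheme is a kinetic relative of Doi's proof of local smoothing \cite{Doi}, and the third point resembles the radial estimates of Melrose \cite{Mel}. The norm of $\phi$ in \eqref{main} is of the type used in \cite{BMM}.

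\subsection{Organization of the paper}

Section \ref{sec:pre} gathers elementary tools, two of which are proved in the appendices. Section \ref{sec:av} extends \eqref{toy} to the flow with a field, and Section \ref{sec:mac} adds the background. The three theorems are proved in Section \ref{sec:glob}.

\section{Preliminaries}\label{sec:pre}

\subsection{Vector fields and decay of the density}

The components of $Z$ commute with each other, with $\partial_v$ and with $\T$. Since $\partial_v=H-t\partial_x$,
\begin{equation}\label{dv}
\normm{\partial_vh(t)}_m\lesssim t\,\normm{h(t)}_{m+1}.
\end{equation}
On functions of $x$ the field $H$ acts as $t\partial_x$. So for $\psi=\psi(t,x)$ the quantities $\sum_{|\alpha|\leq m}|\widehat{Z^\alpha\psi}|$ and $\jb{tk}^m|\hat\psi|$ are comparable. Moreover $Z^\alpha\rho=\int Z^\alpha f\,dv$, $w^{-1}\in L^2$, and $\norm{\jb{tk}^{-n}}_{L^2}\lesssim t^{-d/2}$. It follows that
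\begin{equation}\label{rho}
\norm{\jb{tk}^m\hat\rho}_{L^2}+t^{d/2}\norm{\jb{tk}^{m-n}\hat\rho}_{L^1}\lesssim\normm{f(t)}_m,\qquad n\leq m\leq N .
\end{equation}

\subsection{Technical lemmas}

The next two lemmas are standard. Their proofs are in Appendices \ref{app:poi} and \ref{app:vol}.

\begin{lemma}[The potential]\label{lem:poi}
Let $\omega(k)=|k|^\sigma\jb{tk}^m$ with $0\leq\sigma\leq1$, $0\leq m\leq N+2$ and $t\geq1$. Let $p\in\{1,2\}$. If $\norm{\hat\psi}_{L^1}\leq1$, then
\begin{equation}\label{P}
\norm{\omega\widehat{P(\psi)}}_{L^p}\lesssim\norm{\hat\psi}_{L^1}\norm{\omega\hat\psi}_{L^p},\qquad
\norm{\omega\widehat{P(\psi)}}_{L^\infty}\lesssim\norm{\hat\psi}_{L^2}\norm{\omega\hat\psi}_{L^2}.
\end{equation}
There is $c_1>0$, independent of $\eps$, such that for $\rho\in L^2$ with $\norm{\hat\rho}_{L^1}\leq c_1$, equation \eqref{poi} has exactly one solution $\phi\in L^2\cap L^\infty$. It satisfies $\norm{\omega\hat\phi}_{L^p}\leq2\norm{\omega\hat\rho}_{L^p}$ for all such $\omega$ and $p$.
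\end{lemma}

\begin{lemma}[The Volterra equation]\label{lem:vol}
Assume \eqref{pen}. Let $I=[1,T]$, $\theta\in[0,1]$ and $k\neq0$. Suppose that $y\in L^1(I)$ solves
\[
y(t)+\theta\int_1^t|k|^2(t-s)\,\hat\mu\big((t-s)k\big)\,y(s)\,ds=S(t).
\]
Then $\norm y_{L^2(I)}\lesssim\norm S_{L^2(I)}$, and $\norm{\jb{tk}^my}_{L^\infty(I)}\lesssim\norm{\jb{tk}^mS}_{L^\infty(I)}$ for $0\leq m\leq N$.
\end{lemma}

By \eqref{rho} and Lemma \ref{lem:poi}, whenever $\normm{f(t)}_n$ is small enough we have
\begin{equation}\label{phi}
\norm{\jb{tk}^m\hat\phi}_{L^2}+t^{d/2}\norm{\jb{tk}^{m-n}\hat\phi}_{L^1}\lesssim\normm{f(t)}_m,\qquad n\leq m\leq N .
\end{equation}
On an interval $I=[1,T]$ we measure a real vector field $E(t,x)$ by
\[
\A(E)=\int_I\Big(\norm{\hat E}_{L^1}+t^2\norm{|k|\hat E}_{L^1}\Big)\,dt .
\]
The function $t^{-d/2}$ is integrable on $[1,\infty)$. So for $E=-\partial_x\phi$, estimate \eqref{phi} gives
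\begin{equation}\label{AE}
\A(E)\lesssim\sup_{t\in I}\normm{f(t)}_{n+2}.
\end{equation}

\section{Averaging estimates}\label{sec:av}

In this section and the next, $I=[1,T]$ with $T<\infty$, and all functions of $(t,x,v)$ are real. With the weights \eqref{W}, we define
\[
\norm h_\X^2=\norm h_{L^\infty(I;L^2)}^2+\int_I\iint(W_1+W_2)\,|\hat h|^2\,dk\,d\eta\,dt,\qquad
\norm\psi_\Y=\norm\psi_{L^2(I;\dot H^{1/2})},
\]
\[
\norm G_{\X'}=\sup\Big\{\Big|\int_I(G,h)\,dt\Big|:\ \norm h_\X\leq1\Big\}.
\]
Clearly $\norm G_{\X'}\leq\norm G_{L^1(I;L^2)}$, and $\norm h_\X$ is finite for $h\in L^\infty(I;H^1_{x,v})$. A bounded Fourier multiplier with symbol $m(t,k,\eta)$ has norm at most $\sup|m|$ on $\X$. This includes the indicator function of a time interval.

The results of this section are the following.

\begin{proposition}\label{prp:X}
Let $\A(E)\leq1$. Suppose that $h\in L^\infty(I;H^1_{x,v})$ and $G\in L^1(I;L^2)$ satisfy
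\begin{equation}\label{lin}
(\T+E\cdot\partial_v)h=G .
\end{equation}
Then $\norm h_\X\lesssim\norm{h(1)}+\norm G_{\X'}$.
\end{proposition}

\begin{proposition}\label{prp:av}
For $\Psi=\Psi(v)$ and $\Phi=\Phi(t,x,v)$,
\begin{align}
\Big\|\int\Psi h\,dv\Big\|_\Y&\lesssim\norm\Psi_{H^2}\Big(\int_I\iint W_1|\hat h|^2\Big)^{1/2},\label{av1}\\
\Big\|t\int\Phi h\,dv\Big\|_\Y&\lesssim\Big(\sup_{t\in I}\sum_{|\alpha|\leq n+2}\norm{Z^\alpha\Phi(t)}\Big)\norm h_\X .\label{av2}
\end{align}
\end{proposition}

\begin{corollary}\label{cor:dual}
For $\psi=\psi(t,x)$, a vector $\Psi=\Psi(v)$, and $g=g(t,x,v)$,
\begin{align}
\norm{\partial_x\psi\cdot\Psi}_{\X'}&\lesssim\norm\Psi_{H^2}\norm\psi_\Y,\label{du1}\\
\norm{w\,\partial_x\psi\cdot\partial_vg}_{\X'}&\lesssim\norm\psi_\Y\,\sup_{t\in I}\normm{g(t)}_{n+3}.\label{du2}
\end{align}
\end{corollary}

\subsection{The multipliers}

For $s\geq0$ and $k\neq0$ we set
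\begin{equation}\label{lam}
\lambda(s,k,\eta)=3-\min\{2r,1\}\,(2-c),\qquad r=\frac{s|k|}{\jb\eta},\qquad c=\frac{k\cdot\eta}{|k|\jb\eta},
\end{equation}
and $\lambda(s,0,\eta)=3$. This symbol is continuous and even in $(k,\eta)$. Since $|c|<1$, it takes values in $[0,3]$.

\begin{lemma}\label{lem:sym}
The symbol $\lambda$ has the following properties.
\begin{enumerate}
\item[(i)] Along every line $s\mapsto(s,k,\xi-sk)$ it is Lipschitz, and for almost every $s$,
\[
(\partial_s-k\cdot\partial_\eta)\lambda\leq-|k|\jb\eta^{-3}.
\]
\item[(ii)] $\jb\eta\,|\lambda(s,k,\eta)-\lambda(s,k',\eta)|\leq8s|k-k'|$.
\item[(iii)] If $\eta=\eta'-\tau k$ with $0\leq\tau\leq s$, then $\jb\eta\,\lambda(s,k,\eta)\leq6\jb{\eta'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let a dot denote $\partial_s-k\cdot\partial_\eta$. Then
\[
\dot c=-\frac{|k|}{\jb\eta}(1-c^2)\leq-\frac{|k|}{\jb\eta^3},\qquad \dot r=\frac{|k|}{\jb\eta}(1+rc).
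\]
Where $r>\frac12$ we have $\lambda=1+c$, and the claim is the first of these formulas. Where $r\leq\frac12$ we have $\dot r\geq|k|/(2\jb\eta)$. In particular a line meets $\{r=\frac12\}$ at most once. For $r<\frac12$,
\[
\dot\lambda=-2\dot r\,(2-c)+2r\dot c\leq-\frac{|k|}{\jb\eta}.
\]

(ii) We have $|\partial_kr|\leq s/\jb\eta$ and $|\partial_kc|\leq1/|k|$. Thus, away from $k=0$,
\[
|\partial_k\lambda|\leq\frac{6s}{\jb\eta}+\frac{2r}{|k|}=\frac{8s}{\jb\eta}.
\]
Continuity at $k=0$ gives (ii).

(iii) If $\jb\eta\leq2\jb{\eta'}$, use $\lambda\leq3$. Otherwise the inequality $\jb\eta\leq\jb{\eta'}+\tau|k|$ gives $\tau|k|\geq\jb\eta/2$, so $r\geq\frac12$ and $\lambda=1+c$. Hence
\[
\jb\eta\lambda=\jb\eta+\frac{k\cdot\eta}{|k|}\leq\big(\jb{\eta'}+\tau|k|\big)+\big(|\eta'|-\tau|k|\big)\leq2\jb{\eta'}.\qedhere
\]
\end{proof}

Let $\M_1(t)$ and $\M_2(t)$ be the Fourier multipliers with symbols
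\[
m_1=\lambda(t,k,\eta),\qquad m_2=\lambda\Big(1-\frac1t,\ \eta+tk,\ \frac\eta t\Big).
\]
They are self-adjoint and nonnegative, have norm at most $3$, and preserve real functions.

\begin{lemma}\label{lem:mul}
For $j=1,2$ and $t\in I$,
\begin{equation}\label{com}
\norm{[\M_j,E\cdot\partial_v]h}\lesssim t^2\norm{|k|\hat E}_{L^1}\norm h .
\end{equation}
If $\A(E)<\infty$, and $h\in L^\infty(I;H^1_{x,v})$ and $G\in L^1(I;L^2)$ satisfy \eqref{lin}, then
\begin{equation}\label{pos}
\int_I\iint W_j|\hat h|^2\lesssim\norm{h(1)}^2+\A(E)\norm h_{L^\infty(I;L^2)}^2+\Big|\int_I(G,\M_jh)\,dt\Big| .
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lem:sym}(ii) gives, for both values of $j$,
\[
|\eta|\,|m_j(t,k,\eta)-m_j(t,l,\eta)|\leq8t^2|k-l| .
\]
The Fourier transform of the commutator in \eqref{com} is
\[
(2\pi)^{-d}\int\big(m_j(t,k,\eta)-m_j(t,l,\eta)\big)\,i\eta\cdot\hat E(k-l)\,\hat h(l,\eta)\,dl .
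\]
So \eqref{com} follows from Young's inequality.

Next, along a line $\eta=\xi-tk$ we have
\begin{equation}\label{mono}
\frac d{dt}m_j\leq-W_j .
\end{equation}
For $j=1$ this is Lemma \ref{lem:sym}(i). For $j=2$, put $s=1-1/t$. The arguments of $\lambda$ are then $\big(s,\xi,(\xi-k)-s\xi\big)$, and $ds/dt=t^{-2}$. So Lemma \ref{lem:sym}(i) applies again, with $\xi$ in place of $k$.

Since $\T h\in L^1(I;L^2)$, the function $\hat h$ is absolutely continuous along almost every such line. We differentiate $m_j|\hat h|^2$ along these lines, use \eqref{mono} and $m_j\geq0$, and integrate. This yields
\[
(2\pi)^{-2d}\int_I\iint W_j|\hat h|^2\leq3\norm{h(1)}^2+2\int_I\big(G-E\cdot\partial_vh,\ \M_jh\big)\,dt .
\]
The operator $E\cdot\partial_v$ is skew-adjoint, so
\[
2(E\cdot\partial_vh,\M_jh)=\big([\M_j,E\cdot\partial_v]h,h\big).
\]
Now \eqref{pos} follows from \eqref{com}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:X}]
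The $L^2$ identity for \eqref{lin} gives
\[
\norm{h(t)}^2=\norm{h(1)}^2+2\int_1^t(G,h)\,ds\leq\norm{h(1)}^2+2\norm G_{\X'}\norm h_\X .
\]
Insert this in \eqref{pos} and use $\norm{\M_jh}_\X\leq3\norm h_\X$. We get $\norm h_\X^2\lesssim\norm{h(1)}^2+\norm G_{\X'}\norm h_\X$, which is the assertion.
\end{proof}

\subsection{Velocity averages}

\begin{proof}[Proof of Proposition \ref{prp:av}]
The Fourier transform of $\int\Psi h\,dv$ is $(2\pi)^{-d}\int\hat\Psi(-\eta)\hat h(k,\eta)\,d\eta$. The Cauchy--Schwarz inequality with the weight $\jb\eta^{3/2}$ gives \eqref{av1}.

To prove \eqref{av2}, fix $t$ and pass to the variables
\[
\xi=\eta+tk,\qquad\zeta=\eta/t .
\]
This change has Jacobian one. We write $\tilde h(\xi,\zeta)=\hat h(k,\eta)$, and define $\tilde\Phi$ in the same way. The Fourier transform of $\int\Phi h\,dv$ at frequency $l$ is a constant multiple of
\[
\iint\hat\Phi(l-k,-\eta)\,\hat h(k,\eta)\,dk\,d\eta=\iint\tilde\Phi(tl-\xi,-\zeta)\,\tilde h(\xi,\zeta)\,d\xi\,d\zeta .
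\]
Set
\[
a(\xi)=\jb\xi^{1/2}\norm{\jb\zeta^{3/2}\tilde\Phi(\xi,\cdot)}_{L^2},\qquad
b(\xi)=\jb\xi^{1/2}\norm{\jb\zeta^{-3/2}\tilde h(\xi,\cdot)}_{L^2}.
\]
Since $|tl|\leq2\jb{tl-\xi}\jb\xi$, the integral above, multiplied by $|l|^{1/2}$, is at most $Ct^{-1/2}(a*b)(tl)$ in modulus. Taking the $L^2$ norm in $l$, we find
\[
t\,\Big\|\int\Phi h\,dv\Big\|_{\dot H^{1/2}}\lesssim t^{\frac{1-d}2}\norm a_{L^1}\norm b_{L^2}\leq t^{-1}\norm a_{L^1}\norm b_{L^2},
\]
because $d\geq3$.

The symbols of $H$ and $\partial_x$ are $i\xi$ and $ik$, and $|\zeta|\leq|\xi|+|k|$. As $n>d/2$,
\[
\norm a_{L^1}\lesssim\norm{\jb\xi^{n+1/2}\jb\zeta^{3/2}\tilde\Phi}_{L^2}\lesssim\sum_{|\alpha|\leq n+2}\norm{Z^\alpha\Phi}.
\]
Finally $\jb\xi\leq1+|\xi|$, so
\[
\int_It^{-2}\norm b_{L^2}^2\,dt\lesssim\int_It^{-2}\norm h^2\,dt+\int_I\iint W_2|\hat h|^2\lesssim\norm h_\X^2 .
\]
The last three displays prove \eqref{av2}.
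\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dual}]
For a vector $V(t,x)$ we have $|\int_I\int\partial_x\psi\cdot V\,dx\,dt|\lesssim\norm\psi_\Y\norm V_\Y$. Taking $V=\int\Psi h\,dv$ and using \eqref{av1} gives \eqref{du1}. For \eqref{du2}, take $V=t\int\Phi h\,dv$ with $\Phi=t^{-1}w\,\partial_vg$, and use \eqref{av2} and \eqref{dv}.
\end{proof}

\section{Macroscopic estimates}\label{sec:mac}

We now add the linear term produced by $\mu$. This term is not small, so the potential has to be estimated through \eqref{pen}.

\begin{proposition}\label{prp:mac}
There is $c_2>0$, depending only on $d,q$ and $\mu$, such that the following holds for every $\eps\in[0,1]$. Let $\A(E)\leq c_2$, and suppose that
\[
(\T+E\cdot\partial_v)h=\partial_x\psi\cdot\partial_v\mu+G,\qquad(1-\eps^2\Delta_x)\psi=\int h\,dv+R,
\]
with $wh\in L^\infty(I;H^1_{x,v})$, $\psi\in L^\infty(I;H^2_x)$ and $wG\in L^1(I;L^2)$. Then
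\[
\norm{wh}_\X+\norm\psi_\Y\lesssim\norm{wh(1)}+\norm{wG}_{\X'}+\norm R_\Y .
\]
\end{proposition}

Put $\Psi=w\,\partial_v\mu$, and let $u_0$ be the free response to the potential:
\[
\T u_0=\partial_x\psi\cdot\Psi,\qquad u_0(1)=0 .
\]
Then $u_0\in L^\infty(I;H^1_{x,v})$, and
\begin{equation}\label{u0}
\hat u_0(t,k,\eta)=\int_1^ti\,\hat\psi(s,k)\,k\cdot\hat\Psi\big(\eta+(t-s)k\big)\,ds .
\end{equation}
The derivative $\partial_vu_0$ is not controlled by $\norm\psi_\Y$. The next lemma shows that it is controlled once $\M_1$ has been applied.

\begin{lemma}\label{lem:out}
We have $\norm{u_0}_\X\lesssim\norm\psi_\Y$ and
\[
\norm{\M_1(E\cdot\partial_vu_0)}_{L^1(I;L^2)}\lesssim\A(E)\norm\psi_\Y .
\]
\end{lemma}

\begin{proof}
The first bound follows from Proposition \ref{prp:X} with $E=0$ and from \eqref{du1}.

In \eqref{u0} write $\eta'=\eta+(t-s)k$. Since $0\leq t-s\leq t$, Lemma \ref{lem:sym}(iii) gives
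\[
|\eta|\,m_1\,|\hat u_0|\leq6\int_1^t|k|\,|\hat\psi(s,k)|\,\jb{\eta'}\,|\hat\Psi(\eta')|\,ds .
\]
We have $\int_\R|k|\jb{\eta'}^{-2}ds\leq\pi$. By the Cauchy--Schwarz inequality,
\[
\big(|\eta|\,m_1\,|\hat u_0|\big)^2\lesssim\int_1^t|k|\,|\hat\psi(s,k)|^2\,\jb{\eta'}^4|\hat\Psi(\eta')|^2\,ds .
\]
Integration in $\eta$ and $k$ yields $\norm{\partial_v\M_1u_0(t)}\lesssim\norm\Psi_{H^2}\norm\psi_\Y$. Now write
\[
\M_1(E\cdot\partial_vu_0)=E\cdot\partial_v\M_1u_0+[\M_1,E\cdot\partial_v]u_0 .
\]
By \eqref{com} and the first bound, the $L^2$ norm of the right-hand side is at most
\[
C\big(\norm{\hat E}_{L^1}+t^2\norm{|k|\hat E}_{L^1}\big)\norm\psi_\Y .
\]
It remains to integrate in time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:mac}]
Let $u=wh$ and $\A=\A(E)\leq1$, and set
\[
Y=\norm u_\X+\norm\psi_\Y,\qquad D=\norm{u(1)}+\norm{wG}_{\X'}+\norm R_\Y .
\]
The quantity $Y$ is finite by assumption.

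{\it Step 1. The distribution.} The function $u$ solves
\[
(\T+E\cdot\partial_v)u=\partial_x\psi\cdot\Psi+G_1,\qquad G_1=wG+\frac{E\cdot\partial_vw}{w}\,u .
\]
Since $|\partial_vw|\lesssim w$, we have $\norm{G_1}_{\X'}\lesssim D+\A Y$. Proposition \ref{prp:X} and \eqref{du1} give
\begin{equation}\label{uX}
\norm u_\X\lesssim D+\A Y+\norm\psi_\Y .
\end{equation}

{\it Step 2. The remainder.} The difference $u_1=u-u_0$ satisfies $\norm{u_1}_\X\lesssim Y$, by Lemma \ref{lem:out}. It solves
\[
(\T+E\cdot\partial_v)u_1=G_1-E\cdot\partial_vu_0,\qquad u_1(1)=u(1).
\]
We apply \eqref{pos} with $j=1$. The source terms are bounded by
\[
\Big|\int_I(G_1,\M_1u_1)\,dt\Big|\lesssim(D+\A Y)Y,\qquad
\Big|\int_I\big(\M_1(E\cdot\partial_vu_0),u_1\big)\,dt\Big|\lesssim\A Y^2,
\]
the second one by Lemma \ref{lem:out}. Let $\rho_1=\int w^{-1}u_1\,dv$. As $w^{-1}\in H^2$, estimates \eqref{av1} and \eqref{pos} yield
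\begin{equation}\label{r1}
\norm{\rho_1}_\Y^2\lesssim D^2+DY+\A Y^2 .
\end{equation}

{\it Step 3. The potential.} The function $w^{-1}u_0$ is given by \eqref{u0} with $\partial_v\mu$ in place of $\Psi$. Setting $\eta=0$ there, we see that its density has Fourier transform
\[
-\int_1^t|k|^2(t-s)\,\hat\mu\big((t-s)k\big)\,\hat\psi(s,k)\,ds .
\]
Hence, for almost every $k$, the function $y=(1+\eps^2|k|^2)\hat\psi(\cdot,k)$ solves the equation of Lemma \ref{lem:vol} with
\[
\theta=(1+\eps^2|k|^2)^{-1},\qquad S=\hat\rho_1+\hat R .
\]
We square the $L^2$ bound of that lemma, multiply by $|k|$ and integrate in $k$. This gives $\norm\psi_\Y\lesssim\norm{\rho_1}_\Y+\norm R_\Y$. Together with \eqref{uX} and \eqref{r1}, we obtain
\[
Y\lesssim D+(DY)^{1/2}+\A^{1/2}Y .
\]
If $c_2$ is small enough, then $Y\lesssim D$.
\end{proof}

\section{Global-in-time estimates}\label{sec:glob}

Throughout this section $\delta_1>0$ is a small constant depending only on $d,q,N$ and $\mu$. We choose it so that the bound $\sup_I\normm f_{N-1}\leq\delta_1$ implies \eqref{phi}, $\norm{\hat\phi}_{L^1}\leq1$ and, through \eqref{AE}, $\A(E)\leq c_2$.

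\subsection{Uniform bounds and stability}

\begin{proposition}\label{prp:ap}
Let $f\in L^\infty(I;H^{N+2}_q)$ be a solution on $I=[1,T]$, and put
\[
\E=\E(T)=\sum_{|\alpha|\leq N}\big(\norm{wZ^\alpha f}_\X+\norm{Z^\alpha\phi}_\Y\big).
\]
If $\E\leq\delta_1$, then $\E\lesssim\norm{\fin}_{H^N_q}+\E^2$.
\end{proposition}

\begin{proof}
Let $\E_m$ be the part of the sum with $|\alpha|\leq m$, and let $\E_{-1}=0$. Fix $\alpha$ with $|\alpha|=m\leq N$. Applying $Z^\alpha$ to \eqref{vla} and \eqref{poi}, we find that $h=Z^\alpha f$ and $\psi=Z^\alpha\phi$ solve the system of Proposition \ref{prp:mac}, with
\[
R=-Z^\alpha P(\phi),\qquad G=G^{\rm lin}+G^{\rm nl},
\]
\[
G^{\rm lin}=\sum_{\substack{\beta+\gamma=\alpha\\ \gamma\neq0}}\binom\alpha\beta\partial_xZ^\beta\phi\cdot\partial_vZ^\gamma\mu,\qquad
G^{\rm nl}=\sum_{\substack{\beta+\gamma=\alpha\\ \beta\neq0}}\binom\alpha\beta\partial_xZ^\beta\phi\cdot\partial_vZ^\gamma f .
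\]
The regularity required in that proposition follows from $f\in L^\infty(I;H^{N+2}_q)$ and Lemma \ref{lem:poi}. We bound the three source terms in turn.

\smallskip\noindent\underline{\it Estimate on $R$.}
By \eqref{P} with $\omega=|k|^{1/2}\jb{tk}^N$, and by \eqref{phi}, we have $\norm R_\Y\lesssim\E^2$.

\smallskip\noindent\underline{\it Estimate on $G^{\rm lin}$.}
Each $Z^\gamma\mu$ is either zero or a derivative of $\mu$, and here $|\beta|\leq m-1$. So \eqref{du1} gives $\norm{wG^{\rm lin}}_{\X'}\lesssim\E_{m-1}$.

\smallskip\noindent\underline{\it Estimate on $G^{\rm nl}$.}
Here $|\gamma|\leq N-1$. If $|\beta|\leq N-n-1$, then \eqref{phi} and \eqref{dv} give
\begin{equation}\label{low}
\norm{w\,\partial_xZ^\beta\phi\cdot\partial_vZ^\gamma f}\lesssim t^{-1}\norm{\jb{tk}^{|\beta|+1}\hat\phi}_{L^1}\cdot t\,\normm f_N\lesssim t^{-d/2}\E^2,
\end{equation}
which is integrable in time. If $|\beta|\geq N-n$, then $|\gamma|\leq n$, and so $|\gamma|+n+3\leq N$. In this case \eqref{du2} gives
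\begin{equation}\label{high}
\norm{w\,\partial_xZ^\beta\phi\cdot\partial_vZ^\gamma f}_{\X'}\lesssim\norm{Z^\beta\phi}_\Y\,\sup_I\normm f_N\lesssim\E^2 .
\end{equation}

\smallskip
Proposition \ref{prp:mac} now yields
\[
\E_m\lesssim\norm{\fin}_{H^N_q}+\E_{m-1}+\E^2,\qquad0\leq m\leq N .
\]
Induction on $m$ finishes the proof.
\end{proof}

\begin{proposition}\label{prp:st}
Let $f$ and $f'$ be solutions on $I=[1,T]$, with the same $\kappa$ and with Debye lengths $\eps,\eps'\in[0,1]$. Suppose that $\normm f_{N-1}\leq\delta_1$ and $\normm{f'}_{N-1}\leq\delta_1$ on $I$. If $\delta_1$ is small enough, then
\[
\norm{w(f-f')}_\X+\norm{\phi-\phi'}_\Y+\sup_I\norm{\phi-\phi'}_{L^2}\lesssim\norm{w(\fin-\fin')}+|\eps^2-\eps'^2| .
\]
\end{proposition}

\begin{proof}
The differences $h=f-f'$ and $\psi=\phi-\phi'$ solve the system of Proposition \ref{prp:mac}, with $E=-\partial_x\phi$ and
\[
G=\partial_x\psi\cdot\partial_vf',\qquad R=(\eps^2-\eps'^2)\Delta_x\phi'-b\,\psi,\qquad b=\kappa\int_0^1\big(e^{\phi'+s\psi}-1\big)\,ds .
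\]
Since $n+3\leq N-1$, estimate \eqref{du2} gives $\norm{wG}_{\X'}\lesssim\delta_1\norm\psi_\Y$. By \eqref{P} and \eqref{phi},
\[
\norm{\hat b}_{L^1}+t\,\norm{|k|^{1/2}\hat b}_{L^1}+t^2\norm{\Delta_x\phi'}_{H^1}\lesssim\delta_1 .
\]
The equation for $\psi$ gives $\norm\psi_{L^2}\lesssim\norm{wh}+\norm R_{L^2}$. Absorbing the term $b\psi$, we get
\begin{equation}\label{psiL2}
\norm{\psi(t)}_{L^2}\lesssim\norm{wh(t)}+|\eps^2-\eps'^2| .
\end{equation}
From $|k|^{1/2}\leq|k-l|^{1/2}+|l|^{1/2}$ and Young's inequality,
\[
\norm{b\psi}_{\dot H^{1/2}}\lesssim\delta_1\norm\psi_{\dot H^{1/2}}+\delta_1t^{-1}\norm\psi_{L^2}.
\]
Therefore
\[
\norm R_\Y\lesssim|\eps^2-\eps'^2|+\delta_1\big(\norm\psi_\Y+\norm{wh}_\X\big).
\]
We apply Proposition \ref{prp:mac}, absorb the terms with a factor $\delta_1$, and use \eqref{psiL2}.
\end{proof}

\begin{proof}[Completing the proof of Theorem \ref{thm:global}]
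{\it Step 1. Positive Debye length and smoother data.} Let $\eps>0$ and $\fin\in H^{N+2}_q$. Consider densities with $\norm{\hat\rho}_{L^1}\leq c_1$. By Lemma \ref{lem:poi} and \eqref{poi}, they satisfy $\norm E_{H^m}\leq C_\eps\norm\rho_{H^m}$ for $m\leq N+2$, and the map $\rho\mapsto E$ is Lipschitz in $L^2$. So no derivative is lost. The usual iteration for Vlasov equations gives a local solution in $L^\infty_tH^{N+2}_q\cap C_tH^{N+1}_q$, and Leibniz's formula gives
\[
\frac d{dt}\norm f_{H^{N+2}_q}\leq C_\eps\big(1+\norm f_{H^N_q}\big)\norm f_{H^{N+2}_q}.
\]
The solution thus continues for as long as $\normm f_N\leq\delta_1$.

The function $T\mapsto\E(T)$ is continuous, and $\E(1)\lesssim\delta$. If $\delta\leq2\delta_0$ and $\delta_0$ is small, Proposition \ref{prp:ap} and a continuity argument show that
\[
\E(T)\leq C\delta\leq\delta_1/2
\]
throughout the lifespan. Hence the solution is global and satisfies \eqref{main}. The constants $\delta_0$ and $C$ do not depend on $\eps$.

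{\it Step 2. The general case.} Let $\eps\in[0,1]$ and $\norm{\fin}_{H^N_q}\leq\delta_0$. Choose $\eps_j\in(0,1]$ with $\eps_j\to\eps$, and $\fin^j\in H^{N+2}_q$ with $\fin^j\to\fin$ in $H^N_q$. By Proposition \ref{prp:st}, the solutions of Step 1 are such that $wf^j$ and $\phi^j$ are Cauchy sequences in $L^2$, uniformly for $t\geq1$. By interpolation with \eqref{main} and \eqref{phi}, $(f^j)^\sharp$ converges in $H^{N-1}_q$ and $\phi^j$ converges in $H^{N-1}_x$, again uniformly in time.

The limit is a global solution. It satisfies \eqref{main} by lower semicontinuity, and \eqref{decay} follows from \eqref{rho} and \eqref{phi}.

{\it Step 3. Uniqueness.} The solution just built satisfies $\normm f_{N-1}\leq\delta_1/2$. Suppose another solution $f'$ agrees with it on $[1,T]$, for some $T\geq1$. By continuity, $\normm{f'}_{N-1}\leq\delta_1$ on a longer interval. By Proposition \ref{prp:st} the two agree on that interval too. Hence $f'=f$.

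{\it Step 4. Scattering.} Let $|\alpha|\leq N-1$ and $1\leq t_1<t_2$. We have
\[
\T Z^\alpha f=G_\alpha:=Z^\alpha\big(\partial_x\phi\cdot\partial_v(\mu+f)\big).
\]
Estimates \eqref{du1}, \eqref{low} and \eqref{high} apply to all the terms of $G_\alpha$. This now includes the term with $\beta=0$, because $|\gamma|\leq N-1$. Restricting them to $[t_1,t_2]$, we obtain
\[
\norm{\mathbf 1_{[t_1,t_2]}\,wG_\alpha}_{\X'}\lesssim\Big(\int_{t_1}^\infty\norm{|k|^{1/2}\jb{tk}^N\hat\phi}_{L^2}^2\,dt\Big)^{1/2}+t_1^{1-d/2}=:o(t_1).
\]
By \eqref{main}, $o(t_1)\to0$ as $t_1\to\infty$.

Let $g$ solve $\T g=0$ with $\norm{g(1)}=1$. Then $\norm g_\X\lesssim1$ by \eqref{toy}, and $g^\sharp$ is independent of time. Thus
\[
\big|\big(w(Z^\alpha f)^\sharp(t_2)-w(Z^\alpha f)^\sharp(t_1),\ g^\sharp\big)\big|=\Big|\int_{t_1}^{t_2}(wG_\alpha,g)\,dt\Big|\lesssim o(t_1).
\]
Taking the supremum over $g$ gives $\norm{f^\sharp(t_2)-f^\sharp(t_1)}_{H^{N-1}_q}\lesssim o(t_1)$. So $f^\sharp(t)$ converges in $H^{N-1}_q$, and its limit lies in $H^N_q$ by \eqref{main}.
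\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Apply Proposition \ref{prp:st} with $\eps'=0$, and let $T\to\infty$. The map $h\mapsto h^\sharp$ preserves $\norm{wh}$, so the bound passes to $f^\eps_\infty-f^0_\infty$. The last assertion follows by interpolation with \eqref{main}.
\end{proof}

\subsection{Improved decay for integrable data}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Set $m=N-8$, $B=\norm{\fin}_{W^{m,1}}$ and $\mathcal N=\partial_x\phi\cdot\partial_vf$. By Duhamel's formula and \eqref{poi}, the function $y=(1+\eps^2|k|^2)\hat\phi$ solves the equation of Lemma \ref{lem:vol} with $\theta=(1+\eps^2|k|^2)^{-1}$ and
\[
S(t,k)=\widehat{\fin}\big(k,(t-1)k\big)+\int_1^t\widehat{\mathcal N}\big(s,k,(t-s)k\big)\,ds-\widehat{P(\phi)}(t,k).
\]
At time $s$ and frequency $\big(k,(t-s)k\big)$, the symbol of $H$ equals $itk$. Together with \eqref{P} and \eqref{phi}, this gives
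\[
\jb{tk}^m|S(t,k)|\lesssim B+\int_1^t\sum_{|\alpha|\leq m}\norm{Z^\alpha\mathcal N(s)}_{L^1_{x,v}}\,ds+\delta^2 .
\]
By Leibniz's formula, the Cauchy--Schwarz inequality and \eqref{dv},
\[
\sum_{|\alpha|\leq m}\norm{Z^\alpha\mathcal N(s)}_{L^1_{x,v}}\lesssim s^{-1}\norm{\jb{sk}^{m+1}\hat\phi}_{L^2}\cdot s\,\normm f_{m+1}\lesssim\delta\,\norm{\jb{sk}^{m+1}\hat\phi}_{L^2}.
\]
Let $\Lambda(T)$ be the essential supremum of $\jb{tk}^m|y(t,k)|$ over $t\leq T$ and $k\in\R^d$. Lemma \ref{lem:vol} yields
\begin{equation}\label{Lam}
\Lambda(T)\lesssim B+\delta^2+\delta\int_1^T\norm{\jb{sk}^{m+1}\hat\phi(s)}_{L^2}\,ds .
\end{equation}
In particular $\Lambda(T)$ is finite, by \eqref{phi}.

We split the last norm into two regions. Where $\jb{sk}\leq s^{1/6}$ we use $|\hat\phi|\leq\Lambda(T)\jb{sk}^{-m}$. Elsewhere we use \eqref{phi} at order $N=m+8$. This gives
\[
\norm{\jb{sk}^{m+1}\hat\phi(s)}_{L^2}\lesssim\Lambda(T)\,s^{-\frac d2+\frac16(1+\frac d2)}+\delta s^{-\frac76}\leq\big(\Lambda(T)+\delta\big)\,s^{-\frac{13}{12}} .
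\]
If $\delta_0$ is small enough, \eqref{Lam} implies $\Lambda(T)\lesssim B+\delta$ for every $T$. Since $\hat\rho=y+\widehat{P(\phi)}$, we conclude that
\[
|\hat\rho(t,k)|+|\hat\phi(t,k)|\lesssim(B+\delta)\jb{tk}^{-m}.
\]
Multiplying by $|k|^{|\beta|}$ with $|\beta|\leq m-d-1$ and integrating in $k$ proves the theorem.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:poi}}\label{app:poi}

The weight $\omega$ is radial and nondecreasing, and $\omega(jk)\leq j^{N+3}\omega(k)$ for $j\geq1$. Hence
\[
\omega(k_1+\dots+k_j)\leq j^{N+3}\big(\omega(k_1)+\dots+\omega(k_j)\big).
\]
For $j\geq2$, Young's inequality then gives
\begin{align*}
\norm{\omega\widehat{\psi^j}}_{L^p}&\leq j^{N+4}\norm{\hat\psi}_{L^1}^{j-1}\norm{\omega\hat\psi}_{L^p},\\
\norm{\omega\widehat{\psi^j}}_{L^\infty}&\leq j^{N+4}\norm{\hat\psi}_{L^1}^{j-2}\norm{\hat\psi}_{L^2}\norm{\omega\hat\psi}_{L^2}.
\end{align*}
Dividing by $j!$ and summing proves \eqref{P}.

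If $c_1$ is small, the map $\phi\mapsto(1-\eps^2\Delta_x)^{-1}(\rho-P(\phi))$ is a contraction of the ball $\{\norm{\hat\phi}_{L^1}\leq2c_1\}$. By \eqref{P}, its iterates starting from $\phi_0=0$ satisfy
\[
\norm{\omega\hat\phi_{i+1}}_{L^p}\leq\norm{\omega\hat\rho}_{L^p}+\tfrac12\norm{\omega\hat\phi_i}_{L^p}.
\]
By Fatou's lemma, the fixed point obeys the stated bounds.

For uniqueness, take two solutions in $L^2\cap L^\infty$. When $\eps>0$ both lie in $H^2$. We subtract their equations and multiply by their difference. The two solutions then coincide, because $\phi\mapsto\phi+P(\phi)$ is strictly increasing.\qed

\section{Proof of Lemma \ref{lem:vol}}\label{app:vol}

Put $e=k/|k|$ and $K(r)=r\hat\mu(re)$ for $r\geq0$. The kernel of the equation is $\theta|k|K(|k|(t-s))$, and the Laplace transform of $K$ is $\mathcal L(\cdot,e)$. Each function $r^jK$ vanishes at $r=0$. Two integrations by parts therefore give
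\[
|\partial_z^j\mathcal L(z,e)|\leq C_j\jb z^{-2}\qquad\text{for }\operatorname{Re}z\geq0,\ j\geq0,
\]
uniformly in $e$. By \eqref{pen}, the function $Q=\theta\mathcal L/(1+\theta\mathcal L)$ is holomorphic for $\operatorname{Re}z>0$ and obeys the same bounds, uniformly in $\theta$ and $e$. Define
\[
\Gamma(r)=\frac1{2\pi}\int_\R e^{i\tau r}Q(i\tau)\,d\tau .
\]
Shifting the contour shows that $\Gamma(r)=0$ for $r<0$. Integration by parts gives $|\Gamma(r)|\leq C_j\jb r^{-j}$ for every $j$. Comparing Laplace transforms, we find $\Gamma+\theta K*\Gamma=\theta K$. Consequently
\[
y(t)=S(t)-\int_1^t|k|\,\Gamma\big(|k|(t-s)\big)\,S(s)\,ds .
\]
The $L^2$ bound follows from Young's inequality. The weighted bound follows from $\jb{tk}\leq2\jb{sk}\jb{(t-s)k}$ and the decay of $\Gamma$.\qed

\begin{thebibliography}{99}

\bibitem{AHL} R. Alexandre, F. H\'erau and W.-X. Li, Global hypoelliptic and symbolic estimates for the linearized Boltzmann operator without angular cutoff, \emph{J. Math. Pures Appl.} 126 (2019).

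\bibitem{AL} D. Ars\'enio and N. Lerner, An energy method for averaging lemmas, \emph{Pure Appl. Anal.} 3 (2021).

\bibitem{Bar} A. Baradat, Nonlinear instability in Vlasov type equations around rough velocity profiles, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020).

\bibitem{BB} C. Bardos and N. Besse, The Cauchy problem for the Vlasov--Dirac--Benney equation and related issues in fluid mechanics and semi-classical limits, \emph{Kinet. Relat. Models} 6 (2013).

\bibitem{BD} C. Bardos and P. Degond, Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 2 (1985).

\bibitem{BN} C. Bardos and A. Nouri, A Vlasov equation with Dirac potential used in fusion plasmas, \emph{J. Math. Phys.} 53 (2012).

\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping in finite regularity for unconfined systems with screened interactions, \emph{Comm. Pure Appl. Math.} 71 (2018).

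\bibitem{Bre} Y. Brenier, Convergence of the Vlasov--Poisson system to the incompressible Euler equations, \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{CLN} S. Chaturvedi, J. Luk and T. T. Nguyen, The Vlasov--Poisson--Landau system in the weakly collisional regime, \emph{J. Amer. Math. Soc.} 36 (2023).

\bibitem{CLX} J.-L. Chen, W.-X. Li and C.-J. Xu, Sharp regularization effect for the non-cutoff Boltzmann equation with hard potentials, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} (2025).

\bibitem{Doi} S. Doi, On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions, \emph{J. Math. Kyoto Univ.} 34 (1994).

\bibitem{FOPW} P. Flynn, Z. Ouyang, B. Pausader and K. Widmayer, Scattering map for the Vlasov--Poisson system, \emph{Peking Math. J.} 6 (2023).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988).

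\bibitem{Gre} E. Grenier, Oscillations in quasineutral plasmas, \emph{Comm. Partial Differential Equations} 21 (1996).

\bibitem{HK} D. Han-Kwan, Quasineutral limit of the Vlasov--Poisson system with massless electrons, \emph{Comm. Partial Differential Equations} 36 (2011).

\bibitem{HKH} D. Han-Kwan and M. Hauray, Stability issues in the quasineutral limit of the one-dimensional Vlasov--Poisson equation, \emph{Comm. Math. Phys.} 334 (2015).

\bibitem{HKN} D. Han-Kwan and T. T. Nguyen, Ill-posedness of the hydrostatic Euler and singular Vlasov equations, \emph{Arch. Ration. Mech. Anal.} 221 (2016).

\bibitem{HNR} D. Han-Kwan, T. T. Nguyen and F. Rousset, Asymptotic stability of equilibria for screened Vlasov--Poisson systems via pointwise dispersive estimates, \emph{Ann. PDE} 7 (2021).

\bibitem{HKR} D. Han-Kwan and F. Rousset, Quasineutral limit for Vlasov--Poisson with Penrose stable data, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

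\bibitem{HNX} L. Huang, Q.-H. Nguyen and Y. Xu, Sharp estimates for screened Vlasov--Poisson system around Penrose-stable equilibria in $\R^d$, $d\geq3$, arXiv preprint (2022).

\bibitem{IRW} M. Iacobelli, S. Rossi and K. Widmayer, On the stability of vacuum in the screened Vlasov--Poisson equation, arXiv preprint (2024).

\bibitem{JLT} P.-E. Jabin, H.-Y. Lin and E. Tadmor, Commutator method for averaging lemmas, \emph{Anal. PDE} 15 (2022).

\bibitem{JN} P.-E. Jabin and A. Nouri, Analytic solutions to a strongly nonlinear Vlasov equation, \emph{C. R. Math. Acad. Sci. Paris} 349 (2011).

\bibitem{LLW} W.-X. Li, L. Liu and H. Wang, On the radius of analyticity and Gevrey regularity for the Boltzmann equation, arXiv:2601.13560 (2026).

\bibitem{Mel} R. B. Melrose, Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces, in \emph{Spectral and Scattering Theory}, Dekker, 1994.

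\bibitem{MV} C. Mouhot and C. Villani, On Landau damping, \emph{Acta Math.} 207 (2011).

\bibitem{Smu} J. Smulevici, Small data solutions of the Vlasov--Poisson system and the vector field method, \emph{Ann. PDE} 2 (2016).

\end{thebibliography}

\end{document}
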